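\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Scattering without spatial decay]
{Strichartz estimates of amalgam type and scattering for defocusing wave equations without spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large data scattering for the defocusing wave equation in dimensions $n\ge4$, for an explicit interval of energy-subcritical powers. We assume no symmetry, no spatial decay and no a priori bound. The data are arbitrary elements of the critical Sobolev space whose low frequencies lie in $\dot H^{1/2}\times\dot H^{-1/2}$. The result is new even for smooth data of finite energy. The main tool is a Strichartz estimate in which a potential is measured on one neighborhood of a light cone at a time, so that the energy flux controls it. We apply it to space-time translations, together with an interaction Morawetz estimate along light rays, to obtain a global bound in a Lebesgue space above the critical one. We then apply it to dilations to show that such a bound already implies scattering.
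\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The local theory of nonlinear wave equations rests on the Strichartz estimate \cite{Str}
\begin{equation}\label{str}
\|u\|_{L^{q_0}(\R^{1+n})}+\sup_t\|u[t]\|_{\cH^{1/2}}\lesssim\|u[0]\|_{\cH^{1/2}}+\|\Box u\|_{L^{q_0'}(\R^{1+n})},\qquad q_0=\frac{2(n+1)}{n-1},
\end{equation}
and its relatives. Here $\Box=\partial_t^2-\Delta$, $u[t]=(u(t),\partial_tu(t))$ and $\cH^s=\dot H^s\times\dot H^{s-1}$. Kim, Koh and Seo \cite{KKS} obtained Strichartz estimates in Wiener amalgam spaces, which distinguish the local size of a function from its global distribution, and used them to construct local solutions. In this paper we use estimates of amalgam type to determine the long-time behavior of large real solutions to
\begin{equation}\label{eq}
\Box u+F(u)=0,\qquad u[0]=(f,g),\qquad F(u)=|u|^{k-1}u.
\end{equation}

The scaling $u^\lambda=\lambda^{-2/(k-1)}u(\cdot/\lambda)$ preserves \eqref{eq} and the norm of $\cH^\sigma$, where
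\[
\sigma=\frac n2-\frac2{k-1}.
\]
For $\sigma=1$ this norm is controlled by the energy, and all solutions scatter \cite{SS,BG}. For $1/2<\sigma<1$ it is conjectured that every solution with data in $\cH^\sigma$ is global and scatters; see \cite{DLMM}. Dodson \cite{D2,D4} proved this for radial data. Without symmetry, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved it for $n=3$, assuming that the $\cH^\sigma$ norm stays bounded. Global existence below the energy space is known for certain subcritical Sobolev spaces \cite{KPV} and for a critical Besov space \cite{D3}. Unconditional nonradial scattering goes back to Strauss \cite{St} and Ginibre and Velo \cite{GV}, and was extended by Yang \cite{Y} and Shen \cite{Sh2}. As far as we know, all such results require a finite weighted energy, that is, decay of the data at a polynomial rate.

The difficulty without weights is that energy keeps arriving from spatial infinity, and the amount still to arrive need not decay at any particular rate. The weighted energies which force dispersion are then infinite. One has to show that the incoming waves pass through the nonlinear part of the solution instead of feeding it. The estimate \eqref{str} would give this if the potential $|u|^{k-1}$ were small in $L^{(n+1)/2}(\R^{1+n})$, which is essentially what we want to prove. We show that, at a given frequency, smallness near each single light cone is enough. This can be read off from an energy flux.

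We first define the spaces. We write $z=(t,x)$ and set
\[
p=\frac{n+1}2,\qquad \nu=\frac1{n+1},\qquad \tau_hf=f(\cdot+h),\qquad\delta_h=\tau_h-1.
\]
A \emph{shell of width $\ell$} is a set $\Sigma=\{|t-\psi(x)|\le\ell\}$, where $\psi$ is $1$-Lipschitz. Neighborhoods of forward and backward light cones are the main examples. For $V\ge0$ let $\|V\|_{X_\ell}=\sup_\Sigma\|V\|_{L^p(\Sigma)}$, the supremum being over all shells of width $\ell$. This is the amalgam norm $W(p,\infty)$ with shells in place of balls. Define
\[
\|f\|_{Y_\ell}=\sup_{\|V\|_{X_\ell}\le1}\|V^{1/2}f\|_{L^2},\qquad
\|f\|_{Y^*_\ell}=\sup_{\|g\|_{Y_\ell}\le1}\int|fg|.
\]
The following properties are immediate and will be used without comment.
\begin{itemize}
\item \textit{Invariance}; the norms are monotone in $|f|$ and translation invariant. Hence convolution with a finite measure is bounded on each space.
\item \textit{Inclusion}; $\|f\|_{L^{q_0}}\lesssim\|f\|_{Y_\ell}$ and $\|f\|_{Y_\ell^*}\lesssim\|f\|_{L^{q_0'}}$. If $\ell\le\ell'$, then
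\[
\|f\|_{Y_{\ell'}}\le\|f\|_{Y_\ell}\lesssim(\ell'/\ell)^\nu\|f\|_{Y_{\ell'}},\qquad
\|f\|_{Y^*_{\ell}}\le\|f\|_{Y^*_{\ell'}}\lesssim(\ell'/\ell)^\nu\|f\|_{Y^*_{\ell}}.
\]
\item \textit{H\"older inequalities};
\begin{gather*}
\|V^{1/2}f\|_{Y^*_\ell}\le\|V\|_{X_\ell}^{1/2}\|f\|_{L^2},\qquad
\|Vf\|_{Y^*_\ell}\le\|V\|_{X_\ell}\|f\|_{Y_\ell},\\
\|V^{1/2}f\|_{L^2}^2\le\|Vf\|_{Y^*_\ell}\|f\|_{Y_\ell}.
\end{gather*}
\end{itemize}

\subsection{Strichartz estimates of amalgam type}
Let $\Box_+^{-1}$ and $\Box_-^{-1}$ be the retarded and advanced solution operators.

\begin{thm}\label{thm1}
Let $n\ge3$, $h\in\R^{1+n}$ and $|h|\le\ell$. If $\Box u=0$ and $H\in L^{q_0'}$, then
\begin{equation}\label{T}
\|\delta_h^2u\|_{Y_\ell}\lesssim\|u[0]\|_{\cH^{1/2}},\qquad
\|\delta_h^2\,\Box_\pm^{-1}H\|_{Y_\ell}\lesssim\|H\|_{Y_\ell^*}.
\end{equation}
\end{thm}

\begin{rem}
The second difference suppresses the frequencies below $1/\ell$. The proof uses the analytic families of \cite{Str,KRS}. Weighted $L^2$ estimates with Morrey--Campanato weights are due to Ruiz and Vega \cite{RV} and Koh and Seo \cite{KS}. Weights measured in $L^{(n+1)/2}$ on tubes appear in the work of Carbery, Iliopoulou and Wang \cite{CIW}.
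\end{rem}

\subsection{Application to nonlinear wave equations}
From now on $1/2<\sigma<1$, and
\[
q=\frac{(n+1)(k-1)}2,\qquad \mu=q-k-1=(k-1)\Big(\sigma-\frac12\Big)>0.
\]
We recall the local theory (\cite{LS}; see also \cite{DLMM,D4}). Each datum in $\cH^\sigma$ has a unique maximal solution which is continuous in $\cH^\sigma$ and lies in $L^q(I\times\R^n)$ on compact intervals $I$. Solutions have finite speed of propagation, and small data give global solutions in $L^q(\R^{1+n})$. If $u\in L^q$ on its whole interval of existence, then $u$ is global and scatters in $\cH^\sigma$. Our main result is the following.

\begin{thm}\label{thm2}
Let $n\ge4$ and $k=1+\frac4{n-2\sigma}$, where
\begin{equation}\label{range}
\frac{11}{13}<\sigma<1\quad\text{if}\quad n=4,\qquad 1-\frac1{2(n-2)}<\sigma<1\quad\text{if}\quad n\ge5.
\end{equation}
Then for every $(f,g)\in\cH^\sigma\cap\cH^{1/2}$ the solution to \eqref{eq} is global and belongs to $L^q\cap L^{q_0}(\R^{1+n})$. There are free waves $u_\pm$ such that
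\[
\lim_{t\to\pm\infty}\|u[t]-u_\pm[t]\|_{\cH^\sigma\cap\cH^{1/2}}=0.
\]
\end{thm}

The range is $41/15<k<3$ for $n=4$ and $11/5<k<7/3$ for $n=5$. The heart of the proof is the following criterion. It holds in the whole range $1/2<\sigma<1$ and also for $n=3$.

\begin{thm}\label{thm3}
Let $n\ge3$ and $1/2<\sigma<1$. Let $u$ be a global solution to \eqref{eq} with data in $\cH^\sigma\cap\cH^{1/2}$. Assume that
\begin{equation}\label{crit}
\int_{\R^{1+n}}\min\{|u|^r,|u|^q\}\,dz<\infty\quad\text{for some}\quad q<r<q+\mu.
\end{equation}
Then $u\in L^q(\R^{1+n})$.
\end{thm}

A bound coming from the energy has the scaling of $\cH^1$, so it can only give $r>q$. It says too little about the region where $u$ is small. Theorem \ref{thm3} closes this gap.

\begin{rem}
Theorem \ref{thm2} does not settle the whole conjecture. The regularity of the data is exactly critical, but the hypothesis $(f,g)\in\cH^{1/2}$ is an extra, translation invariant, condition on their low frequencies. Also, we verify \eqref{crit} only in the range \eqref{range}, and not for $n=3$.
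\end{rem}

Several of our devices are adapted from earlier work. Hyperbolic coordinates were used for \eqref{eq} by Tataru \cite{Ta}, Shen \cite{Sh1} and Dodson \cite{D2}. Almost conservation laws and the interaction Morawetz functional come from the Schr\"odinger theory of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Our commutator estimates follow Constantin, E and Titi \cite{CET}. The inductions on frequency are in the spirit of Dodson's long-time Strichartz estimates \cite{D1}. A frequency induction also appears in the recent work of Su and Zhao \cite{SZ} on the cubic Schr\"odinger equation.

\

\noindent\textit{Outline of the paper.}
In Section \ref{sec2} we prove Theorem \ref{thm1} and its analogue for dilations. In Section \ref{sec3} we use the latter to prove Theorem \ref{thm3}, by averaging the solution over dilations and applying an energy inequality in hyperbolic coordinates. Section \ref{sec4} contains the interaction Morawetz estimate. In Section \ref{sec5} we combine it with Theorem \ref{thm1} to get uniform bounds for smooth data. These give \eqref{crit}, and hence Theorem \ref{thm2}, in Section \ref{sec6}.

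\

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the dimension and the exponents. We put $\partial=\nabla_{t,x}$, $U(u)=|u|^{k+1}/(k+1)$ and $E(u[t])=\int(\frac12|\partial u|^2+U(u))\,dx$.

We shall also use a standard consequence of \eqref{str}. If $W\in L^p(I\times\R^n)$ and $0\in I$, the Cauchy problem for $\Box\phi+W\phi=0$ with data in $\cH^{1/2}$ has a unique solution in $L^{q_0}_{\rm loc}$. It has finite speed of propagation, and
\begin{equation}\label{pot}
\|\phi\|_{L^{q_0}(I\times\R^n)}+\sup_{t\in I}\|\phi[t]\|_{\cH^{1/2}}\le C(\|W\|_{L^p})\|\phi[0]\|_{\cH^{1/2}}.
\end{equation}
This applies to solutions of \eqref{eq} and to their differences.

\section{Linear estimates}\label{sec2}

We first formulate the version of Theorem \ref{thm1} for dilations. In the forward cone $\{t>|x|\}$ write $z=e^s\omega$, where $\omega$ lies on the unit hyperboloid $\HH^n$. Then $dz=e^{(n+1)s}ds\,d\omega$. Let $\rho=\frac{n-1}2$. We represent a wave $u$, a source $H$ and a weight $V$ on the cone by the functions
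\begin{equation}\label{rep}
e^{\rho s}u,\qquad e^{(\rho+2)s}H,\qquad e^{2s}V
\end{equation}
on $\R\times\HH^n$. This preserves $\|u\|_{L^{q_0}}$, $\|H\|_{L^{q_0'}}$, $\int Hu$, $\int Vu^2$ and the measure $V^pdz$. The operator $\Box$ becomes $\partial_s^2-\Delta_{\HH}-\rho^2$.

On $\R\times\HH^n$ we let $\tau_h$ be translation in $s$. For waves this is the dilation $u\mapsto e^{\rho h}u(e^h\cdot)$, which acts on free waves as a strongly continuous unitary group on $\cH^{1/2}$. A shell is now a set $\{|s-\psi(\omega)|\le\ell\}$ with $\psi$ $1$-Lipschitz on $\HH^n$. For $0<\ell\le1$ and $g\ge0$ put
\[
[g]_\ell=\sup_\Sigma\int_\Sigma g+\ell\int_{\R\times\HH^n}g,\qquad\|V\|_{X_\ell}=[V^p]_\ell^{1/p},
\]
and define $Y_\ell$ and $Y_\ell^*$ as before. The properties listed in Section \ref{sec1} remain valid. In addition, $\|f\|_{Y_1}\le\|f\|_{L^{q_0}}$.

\begin{prop}\label{hyp}
The estimates \eqref{T} hold on $\R\times\HH^n$ for $|h|\le\ell\le1$. Here $u$ is a free wave on $\R^{1+n}$, and $H$ is extended by zero outside the cone.
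\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1} and Proposition \ref{hyp}]
In both cases we work in the variable $z$. Let $R_\zeta$ be one of the four Fourier multipliers
\[
(|\xi|^2-(\tau\pm i0)^2)^{-\zeta},\qquad(|\xi|^2-\tau^2\pm i0)^{-\zeta}.
\]
They are analytic for $0\le\operatorname{Re}\zeta\le p$, apart from a simple pole of the last two at $\zeta=p$. Their kernels are constant multiples of
\[
\frac{4^{-\zeta}}{\Gamma(\zeta)\Gamma(\zeta+1-p)}1_{\mp t>0}\,(t^2-|x|^2)_+^{\zeta-p},\qquad
\frac{4^{-\zeta}\Gamma(p-\zeta)}{\Gamma(\zeta)}(|x|^2-t^2\mp i0)^{\zeta-p};
\]
see \cite{Ri,GS}. We claim that
\begin{equation}\label{wl2}
\|V^{1/2}\delta_h^2R_1W^{1/2}\|_{L^2\to L^2}\lesssim1\quad\text{if}\quad\|V\|_{X_\ell},\|W\|_{X_\ell}\le1.
\end{equation}
We may take $V,W$ simple and compactly supported. As in \cite{Str,KRS}, we apply Stein's interpolation theorem, here to the family
\[
(p-\zeta)e^{\zeta^2}V^{\zeta/2}\delta_h^2R_\zeta W^{\zeta/2}.
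\]
On $\operatorname{Re}\zeta=0$ it is bounded on $L^2$ by Plancherel's theorem.

Let $\zeta=p+i\gamma$. On each component of the complement of the light cone, the kernel of $R_\zeta$ is a constant times $|t^2-|x|^2|^{i\gamma}$. This function is bounded, and its second derivatives are $O((1+\gamma^2)||t|-|x||^{-2})$. So for translations the kernel of $(p-\zeta)e^{\zeta^2}\delta_h^2R_\zeta$ is at most a constant times
\[
K(z,z')=\sum_\pm\min\big\{1,\ \ell^2\big|t-t'\pm|x-x'|\big|^{-2}\big\}.
\]
For dilations, let $d$ be the hyperbolic distance between $\omega$ and $\omega'$. Then
\[
(t-t')^2-|x-x'|^2=(e^s-e^{s'+d})(e^s-e^{s'-d}),
\]
and $\partial_s^j\log|e^s-e^b|=O(1+|s-b|^{-j})$ for $j=1,2$. So in this case we may take
\[
K(z,z')=\ell^2+\sum_\pm\min\{1,\ \ell^2|s-s'\pm d|^{-2}\}.
\]
In both cases a decomposition into shells of width $\ell$ gives
\[
\sup_z\int K(z,z')W^p(z')\,dz'+\sup_{z'}\int K(z,z')V^p(z)\,dz\lesssim1.
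\]
By the Cauchy--Schwarz inequality, $\iint K\,V^{p/2}(z)|g(z)|\,W^{p/2}(z')|f(z')|$ is at most
\[
\Big(\iint K|g(z)|^2W^p(z')\Big)^{1/2}\Big(\iint K|f(z')|^2V^p(z)\Big)^{1/2}\lesssim\|g\|_{L^2}\|f\|_{L^2}.
\]
This proves \eqref{wl2}.

By \eqref{wl2}, the operator $(\delta_h^2R_1)^*V^{1/2}$ maps $L^2$ to $Y_\ell$. By duality, $\delta_h^2R_1$ maps $Y_\ell^*$ to $Y_\ell$. The first two choices of $R_1$ are $\Box_\pm^{-1}$, which gives the second estimate in \eqref{T}.

Let $\mathcal T$ map data in $\cH^{1/2}$ to the free wave. Then $\mathcal T\mathcal T^*$ has symbol $c\,\delta(|\xi|^2-\tau^2)$, so it is a multiple of the difference of the last two choices of $R_1$. Since $(\delta_h^2)^*V^{1/2}$ maps $L^2$ to $Y_\ell^*$, the operator $V^{1/2}\delta_h^2\mathcal T\mathcal T^*(\delta_h^2)^*V^{1/2}$ is bounded on $L^2$. This gives the first estimate.
\end{proof}

\section{The scattering criterion}\label{sec3}

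In this section we prove Theorem \ref{thm3}. By time reversal it suffices to treat $t\ge0$. Write $r=k+1+2\alpha\mu$, so that $1/2<\alpha<1$. Let $\eta>0$ be a small constant depending only on $n,k,\alpha$. The integral in \eqref{crit} for $u^\lambda$ tends to zero as $\lambda\to\infty$, by dominated convergence. So we may assume
\begin{equation}\label{small}
\int\min\{|u|^r,|u|^q\}\,dz\le\eta^2.
\end{equation}

The data, smoothly cut off to the exterior of a large ball, are small in $\cH^\sigma$. By the small data theory and finite speed of propagation, $u\in L^q(\{t\ge0,\ |x|\ge t+R\})$ for some $R$. By \eqref{pot}, $u[t]\in\cH^{1/2}$ for all $t$. After a time translation we may thus assume that $u\in L^q(\{t\ge0,\ |x|\ge t-1\})$.

Let $D_T=\{t\ge0,\ t^2-|x|^2\le e^{2T}\}$. A point of $D_T$ with $t-|x|\ge1$ has $t\le e^{2T}$. Hence $u\in L^q(D_T)$. The set $D_T$ contains the past, within $t\ge0$, of each of its points. Applying \eqref{pot} with $W=1_{D_T}|u|^{k-1}$, we get $u\in L^{q_0}(D_T)$ and $F(u)\in L^{q_0'}(D_T)$.

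Let $u_L$ be the free wave with data $u[0]$. Then
\[
u_0=u_L-(\Box_+^{-1}-\Box_-^{-1})(1_{D_0}F(u))
\]
is a free wave with data in $\cH^{1/2}$. Fix a large $T$. On $D_T\setminus D_0$ the solution $u$ agrees with $u_0-\Box_+^{-1}(1_{D_T\setminus D_0}F(u))$. Let $\phi$ and $\phi_0$ represent this function and $u_0$ as in \eqref{rep}. Put
\[
c(s)=e^{-\mu s}1_{[0,T]}(s),\qquad H=cF(\phi),\qquad V=c|\phi|^{k-1},\qquad\cU=c|\phi|^{k+1}.
\]
Since $\mu=\rho(k-1)-2$, we have $\phi=\phi_0-\Box_+^{-1}H$, with $\phi\in L^{q_0}$ and $H\in L^{q_0'}$. We keep the letter $u$ for the unweighted value $u(e^s\omega)$. For $0\le s\le T$,
\begin{equation}\label{ident}
\cU\,ds\,d\omega=|u|^{k+1}dz,\qquad V^p=|u|^\mu\,\cU,\qquad|H|=V^{1/2}\cU^{1/2}.
\end{equation}
We use the following proposition, which is proved in the rest of this section.

\begin{prop}\label{boot}
There is $\ell_0>0$, independent of $T$, such that
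\[
\ell\le\ell_0\quad\text{and}\quad[\cU]_\ell\le\eta\qquad\Longrightarrow\qquad[\cU]_\ell\le\eta/2.
\]
\end{prop}

A shell meets each line $\R\times\{\omega\}$ in an interval of length $2\ell$, and $\cU\in L^1$. Hence $[\cU]_\ell\to0$ as $\ell\to0$. Also $[\cU]_{2\ell}\le2[\cU]_\ell$. Induction on the scales $2^{-j}\ell_0$ gives $[\cU]_{\ell_0}\le\eta$, and so
\[
\int_{D_T\setminus D_0}|u|^{k+1}dz\le\eta/\ell_0.
\]
Letting $T\to\infty$, we get $u\in L^{k+1}(\{t\ge0\})$. Since $|u|^q\le|u|^{k+1}+\min\{|u|^r,|u|^q\}$, Theorem \ref{thm3} follows.

\subsection{Estimates for differences}
Assume $[\cU]_\ell\le\eta$. Below, $o(1)$ denotes a quantity which tends to zero with $\ell$, uniformly in $T$. For $0<h\le1$ let $\Lambda_h=\max\{1,h/\ell\}$. We write $\|\cdot\|_h$ and $\|\cdot\|_h^*$ for the norms of $Y_{\ell\Lambda_h}$ and $Y^*_{\ell\Lambda_h}$.

Let $A=\Lambda_h^{-1/\mu}$ and $W=(A^\mu\cU)^{1/p}$. Then $\|W\|_{X_{\ell\Lambda_h}}\lesssim\eta^{2\nu}$. By \eqref{ident}, $V\le W$ where $|u|\le A$, and $|H|=W^{1/2}\cU^{1/2}(|u|/A)^{\nu\mu}$. Since $2\nu\le1\le2\alpha$, we have
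\[
(|u|/A)^{2\nu\mu}\le A^{-2\alpha\mu}\min\{|u|^{2\alpha\mu},|u|^\mu\}\quad\text{if}\quad|u|>A.
\]
Using \eqref{small} we obtain
\begin{equation}\label{lowhigh}
\|V1_{|u|\le A}f\|_h^*\lesssim\eta^{2\nu}\|f\|_h,\qquad\|H1_{|u|>A}\|^*_h\lesssim\eta\Lambda_h^\alpha.
\end{equation}
If $\Sigma$ is a shell of width $O(\ell\Lambda_h)$, then $\int_\Sigma\cU\lesssim\eta\Lambda_h$. Also $\int\cU\le\eta/\ell$. Estimating $|H|$ by $W^{1/2}\cU^{1/2}$ where $|u|\le A$, we get
\begin{equation}\label{layer}
\|H1_\Sigma\|_h^*\lesssim\eta^{\frac12+\nu}\Lambda_h^\alpha,\qquad\|H\|_1^*\lesssim\eta^{\frac12+\nu}\ell^{-\alpha}.
\end{equation}

Next we recall Marchaud's identity. Since $\delta_{2h}=(\tau_h+1)\delta_h$, there are polynomials $\pi_i$ with $\delta_h^i=2^{-i}\delta_{2h}^i+\pi_i(\tau_h)\delta_h^{i+1}$. Iteration gives, for $m=3,4$,
\begin{equation}\label{mar}
\delta_hf=\sum_{j\ge0,\ 2^jh\le1}2^{-j}\,\mathfrak m_j*\delta^m_{2^jh}f+h\,\mathfrak m*f.
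\end{equation}
The measures $\mathfrak m_j,\mathfrak m$ have mass $O(1)$ and involve only forward translations of size $O(1)$. Put $\phi_h^{(m)}=1_{[0,T-mh]}\delta_h^m\phi$ and $\phi^{(0)}=1_{[0,T]}\phi$. We use \eqref{mar} for $s\le T/2$ and its reflection for $s>T/2$. As $T$ is large, this gives
\begin{equation}\label{mar2}
|\phi_h^{(1)}|\le\sum_{j\ge0,\ 2^jh\le1}2^{-j}\Av|\phi^{(3)}_{2^jh}|+h\Av|\phi^{(0)}|.
\end{equation}
Here $\Av$ denotes convolution in $s$ with a positive measure of mass $O(1)$ supported in $[-C,C]$.

Set
\[
B=\sup_{0<h\le1}\Lambda_h^{-\alpha}\|\delta_hH\|_h^*,\qquad
\varepsilon=\sup_{0<h\le1}\Lambda_h^{-\frac{1-\alpha}2}\|(\delta_hu_0)[0]\|_{\cH^{1/2}}.
\]
Then $B<\infty$ because $H\in L^{q_0'}$. By strong continuity of the dilations, $\varepsilon=o(1)$. We take $\ell_0$ so small that $\varepsilon,\ell\le\eta$. Proposition \ref{hyp}, applied to $\delta_h\phi=\delta_h\phi_0-\Box_+^{-1}\delta_hH$, gives
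\begin{equation}\label{d3}
\|\delta_h^3\phi\|_h\lesssim(\eta+B)\Lambda_h^\alpha.
\end{equation}

Let $|b|\lesssim1$. By comparing $|u|$ with $|\tau_bu|$ we see that, for any $A\ge0$,
\begin{equation}\label{cross}
V1_{|u|>A}|\tau_b\phi^{(0)}|\lesssim(1+\tau_b)(|H|1_{|u|>A}),\qquad V|\tau_b\phi^{(0)}|^2\lesssim(1+\tau_b)\,\cU.
\end{equation}
From \eqref{lowhigh}, \eqref{d3} and \eqref{cross},
\begin{equation}\label{Vd3}
\|V\tau_b\phi_h^{(3)}\|_h^*\lesssim(\eta^{2\nu}B+\eta)\Lambda_h^\alpha.
\end{equation}
We insert this in \eqref{mar2}. The norm $\|\cdot\|_h^*$ increases with $h$, and $\Lambda_{2^jh}\le2^j\Lambda_h$. So the sum over $j$ converges, \emph{because $\alpha<1$}. For the last term we use \eqref{cross}, \eqref{layer} and $h\ell^{-\alpha}\le\Lambda_h^\alpha$. Thus
\[
\|V\tau_b\phi_h^{(1)}\|_h^*\lesssim(\eta^{2\nu}B+\eta^{\frac12+\nu})\Lambda_h^\alpha.
\]
On the other hand,
\[
|\delta_hH|\lesssim(V+\tau_hV)|\phi_h^{(1)}|+h|H|+1_{[T-h,T]}|H|+\tau_h(1_{[0,h]}|H|).
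\]
Using \eqref{layer} again we get $B\lesssim\eta^{2\nu}B+\eta^{1/2+\nu}$. For small $\eta$, therefore,
\begin{equation}\label{B}
B\lesssim\eta^{\frac12+\nu}.
\end{equation}
Now \eqref{d3} and \eqref{Vd3} give $\|V^{1/2}\tau_b\phi_h^{(3)}\|_{L^2}\lesssim\eta^{1/2+\nu}\Lambda_h^\alpha$. By \eqref{mar2} and \eqref{cross},
\begin{equation}\label{D}
\int(V+\tau_hV)|\phi_h^{(1)}|^2\lesssim\eta^{1+2\nu}+\ell^2\int\cU\lesssim\eta^{1+2\nu}\qquad(0<h\le2\ell).
\end{equation}

\subsection{The energy inequality}
Fix $0\le\varphi\in C_0^\infty(-1,1)$ with integral one. Let $P$ be convolution in $s$ with $\varphi_\ell=\ell^{-1}\varphi(\cdot/\ell)$, and put $v=P(\phi-\phi_0)$. Then $v=0$ for $s\le-\ell$.

Let $\mathfrak b$ be a Busemann function on $\HH^n$, so that $|\nabla\mathfrak b|=1$ and $\Delta_\HH\mathfrak b=2\rho$. With $\mathcal Dv=\nabla v+\rho v\nabla\mathfrak b$ we have $-\Delta_\HH-\rho^2=\mathcal D^*\mathcal D$. Hence
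\begin{equation}\label{en}
\partial_s\tfrac12(v_s^2+|\mathcal Dv|^2)-\dv(v_s\mathcal Dv)=-v_s\,PH.
\end{equation}
This holds in the sense of distributions. Indeed $v$ is smooth in $s$ with values in $L^{q_0}$, and by elliptic regularity also with values in $W^{2,q_0'}_{\rm loc}\subset H^1_{\rm loc}$.

Let $\chi_0$ equal $1$ on $(-\infty,-2\ell]$, vanish on $[2\ell,\infty)$, and be linear in between. Let $\chi_1$ be either the constant $1$ or $\chi_0(s-\psi(\omega))$, where $\psi$ is $1$-Lipschitz. Put
\[
G=1_{s\le T-\ell}\,\chi_1\,PH.
\]
If $\chi\ge0$ is Lipschitz, has compact support in $s\ge-1$, and satisfies $\chi_s\le-|\nabla\chi|$, then \eqref{en} gives $\int\chi v_sPH\le0$. We take for $\chi$ the product of $\chi_1$, $\chi_0(s+d(\omega,\omega_0)-R)$ and a decreasing approximation of $1_{s\le T-\ell}$, and pass to the limit. Since $v_sPH\in L^1$, we obtain
\begin{equation}\label{key}
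\int G\,\partial_sP\phi\le\int G\,\partial_sP\phi_0.
\end{equation}

\subsubsection{The right side of \eqref{key}}
This term is the work done by the incoming wave. Let $g(b)=\int G\,\tau_b\phi_0$. By \eqref{B} and \eqref{layer}, $\|\delta_hG\|_h^*\lesssim\Lambda_h^\alpha$. Hence, by Proposition \ref{hyp},
\[
|\delta_h^4g|\lesssim\|\delta_hG\|_h^*\,\|\delta_h^3\phi_0\|_h\lesssim\varepsilon\Lambda_h^{\frac{1+\alpha}2},\qquad
|g|\le\|G\|_1^*\,\|\phi_0\|_1\lesssim\ell^{-\alpha}\|\phi_0\|_{L^{q_0}}.
\]
By \eqref{mar} with $m=4$ we get $|\delta_hg|\lesssim\varepsilon+\ell^{1-\alpha}\|\phi_0\|_{L^{q_0}}=o(1)$ for $0<h\le\ell$. Since $\varphi_\ell'$ has mean zero,
\begin{equation}\label{rhs}
\ell\,\Big|\int G\,\partial_sP\phi_0\Big|=o(1).
\end{equation}

\subsubsection{The left side of \eqref{key}}
For $s\le1$ the functions $\phi$, $H$ and $\cU$ do not depend on $T$. By H\"older's inequality the region $s\le\ell$ contributes $o(1)/\ell$. Also $\int_{s\le2\ell}\cU=o(1)$.

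For $\ell\le s\le T-\ell$ write $\phi_i=\phi(s_i,\omega)$, $i=1,2$. Then
\[
PH\,\partial_sP\phi=\iint\varphi_\ell'(s-s_1)\varphi_\ell(s-s_2)e^{-\mu s_2}F(\phi_2)(\phi_1-\phi_2)\,ds_1ds_2,
\]
and
\[
F(\phi_2)(\phi_1-\phi_2)=U(\phi_1)-U(\phi_2)+O\big((|\phi_1|+|\phi_2|)^{k-1}|\phi_1-\phi_2|^2\big).
\]
The term $U(\phi_2)$ drops out. By \eqref{D},
\[
PH\,\partial_sP\phi=c_\ell e^{-\mu s}\partial_sP[U(\phi)]+O_{L^1}(\ell^{-1}\eta^{1+2\nu}),
\]
where $c_\ell\sim1$ is a constant. We multiply by $\chi_1$ and integrate by parts, noting that $e^{-\mu s}P[U(\phi)]\sim P\cU$. The boundary term at $s=T-\ell$ is nonnegative, and the one at $s=\ell$ is $o(1)/\ell$. Together with \eqref{key} and \eqref{rhs} this gives
\begin{equation}\label{flux}
\ell\int_{\ell\le s\le T-\ell}(-\partial_s\chi_1+\mu\chi_1)\,P\cU\lesssim\eta^{1+2\nu}+o(1).
\end{equation}

\subsubsection{Conclusion of the proof}
Let $\cU'=1_{[2\ell,T-2\ell]}\cU$. The two choices of $\chi_1$ in \eqref{flux} bound the two terms of $[\cU']_\ell$. Hence $[\cU']_\ell\lesssim\eta^{1+2\nu}+o(1)$. The layer $s\le2\ell$ contributes $o(1)$. For $T-2\ell\le s\le T$ we have
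\[
\cU\lesssim\tau_{-2\ell}\,\cU'+V|\tau_{-2\ell}\phi_{2\ell}^{(1)}|^2,
\]
and \eqref{D} applies. Altogether $[\cU]_\ell\le C\eta^{1+2\nu}+o(1)$. Choosing first $\eta$ and then $\ell_0$ small proves Proposition \ref{boot}.\qed

\section{Interaction Morawetz estimates}\label{sec4}

We turn to the verification of \eqref{crit}. After integration along parallel light rays, the conservation laws of \eqref{eq} take the form of those of a Schr\"odinger equation in $n-1$ dimensions. When $n-1\ge3$, the interaction functional of \cite{CKSTT} can then be used.

\begin{prop}\label{mor}
Let $n\ge4$. Let $v$ be real and smooth on $\R^{1+n}$, with $v$ and its derivatives rapidly decreasing in $x$, locally uniformly in $t$. Put $G=\Box v+F(v)$ and
\[
\cE=\sup_tE(v[t])+\int|G|(|\partial v|+|v|)\,dz.
\]
Then for every shell $\Sigma$ of width $\ell$, every $h\in\R^{1+n}$ and every $R\ge1$,
\begin{gather}
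\int_\Sigma|v|^{k+1}dz\lesssim\ell\,\cE,\label{fl}\\
\iint_{|z-z'|\le R}|\tau_hv(z)|^2|\partial v(z')|^2\,dz\,dz'\lesssim R^4\cE^2.\label{im}
\end{gather}
\end{prop}

\begin{proof}
The density $e=\frac12|\partial v|^2+U(v)$ satisfies $\partial_te=\dv(v_t\nabla v)+Gv_t$. Testing against a bounded monotone function of $t-\psi(x)$ gives
\begin{equation}\label{fl2}
\int_\Sigma(e+v_t\nabla v\cdot\nabla\psi)\,dz\lesssim\ell\,\cE,
\end{equation}
which implies \eqref{fl}.

For \eqref{im}, write $x=(x_1,y)$ with $y\in\R^d$, $d=n-1$. In the rest of the proof $\nabla$, $\dv$ and $\Delta$ act on $y$. Let $L=\partial_t+\partial_1$ and $\underline L=\partial_t-\partial_1$. Fix $T>0$ and set
\[
\langle f\rangle(a,y)=\int_{-T}^Tf(t,t-a,y)\,dt,\qquad\{f\}(a,y)=f(t,t-a,y)\Big|_{t=-T}^{t=T}.
\]
Then $\langle Lf\rangle=\{f\}$ and $\langle\underline Lf\rangle=\{f\}+2\partial_a\langle f\rangle$. Define
\begin{gather*}
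m=\langle v^2\rangle,\qquad\varrho=\langle(Lv)^2\rangle,\qquad j=-\langle Lv\,\nabla v\rangle,\qquad S=\langle\nabla v\otimes\nabla v\rangle,\\
\pi=\langle\tfrac12Lv\,\underline Lv-\tfrac12|\nabla v|^2-U(v)\rangle.
\end{gather*}
We multiply $L\underline Lv-\Delta v+F(v)=G$ by $Lv$, $\nabla v$ and $v$ in turn, and integrate along the rays. This gives
\begin{align}
\partial_a\varrho+\dv j&=\gamma^0:=\langle GLv\rangle-\{\tfrac12(Lv)^2+\tfrac12|\nabla v|^2+U(v)\},\label{c1}\\
\partial_aj+\dv S+\nabla\pi&=\gamma^1:=\{v_t\nabla v\}-\langle G\nabla v\rangle,\label{c2}\\
\pi&=-\tfrac14\Delta m+\tfrac{k-1}2\langle U(v)\rangle+\tfrac12\{v\underline Lv\}-\tfrac12\langle Gv\rangle.\label{c3}
\end{align}
Clearly $\|\gamma^0\|_{L^1}+\|\gamma^1\|_{L^1}\lesssim\cE$. Taking $\psi=x_1+a$ and $\ell\to0$ in \eqref{fl2} gives
\[
\sup_a\int(\varrho+|j|)\,dy\lesssim\cE.
\]

Let $v_1=\tau_hv$ and $v_2=v$. Quantities with index $1$ are evaluated at $(a,y)$, and those with index $2$ at $(a,y')$. With $\theta(y)=(R^2+|y|^2)^{1/2}$, put
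\[
\mathcal M(a)=\iint\nabla\theta(y-y')\cdot(j_1\varrho_2-\varrho_1j_2)\,dy\,dy'.
\]
By \eqref{c1} and \eqref{c2}, up to an error whose $L^1_a$ norm is $O(\cE^2)$,
\[
\mathcal M'=\iint\nabla^2\theta:(S_1\varrho_2+\varrho_1S_2-2j_1\otimes j_2)+\iint\Delta\theta\,(\pi_1\varrho_2+\varrho_1\pi_2).
\]
The first integrand is the integral over the two rays of $\nabla^2\theta(\Xi,\Xi)$, where
\[
\Xi=Lv_2\nabla v_1-Lv_1\nabla v_2.
\]
It is nonnegative since $\theta$ is convex.

In the second integral we substitute \eqref{c3} and use $0\le\Delta\theta\le d/\theta$. The terms with $U$ are nonnegative. The terms with $Gv$ contribute $O(\cE^2)$, because $R\ge1$. So do the boundary terms, because Hardy's inequality in $\R^d$, $d\ge3$, gives
\[
\int\frac{|v\underline Lv|}{|y-y'|}\,dy\lesssim\|\nabla v\|_{L^2_y}\|\underline Lv\|_{L^2_y}.
\]
For the terms with $\Delta m$ we integrate by parts and use
\[
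-\Delta^2\theta=\frac{(d-1)(d-3)}{\theta^3}+\frac{6(d-3)R^2}{\theta^5}+\frac{15R^4}{\theta^7}\gtrsim R^{-3}1_{|y|\le R}.
\]
Since $\mathcal M(a)\to0$ as $|a|\to\infty$, we conclude that
\[
\int_\R\iint_{|y-y'|\le R}m_1(a,y)\varrho_2(a,y')\,dy\,dy'\,da\lesssim R^3\cE^2.
\]
We apply this to the translates of $v_1$ in $x_1$ by $b$, integrate over $|b|\le2R$, and let $T\to\infty$. This gives \eqref{im} with $Lv$ in place of $\partial v$. The same holds for each $\partial_t\pm\partial_i$, and \eqref{im} follows.
\end{proof}

\section{A priori bounds}\label{sec5}

In this section we assume \eqref{range}. Let $s_1=\frac n2-\frac n{k+1}\in(\sigma,1)$, so that $\dot H^{s_1}\subset L^{k+1}$. We measure the data by
\[
\varepsilon(u)^2=\int\min\{1,|\xi|\}^{2(s_1-\sigma)}\big(|\xi|^{2\sigma}|\hat f|^2+|\xi|^{2\sigma-2}|\hat g|^2\big)\,d\xi.
\]
For any data in $\cH^\sigma$, the quantity $\varepsilon(u^\lambda)$ decreases to zero as $\lambda\to\infty$.

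For data in $C_0^\infty$ and $1/2<\sigma<1$, the solution is global, conserves energy and belongs to $L^q(\R^{1+n})$; see \cite[Theorem 1.1]{Y}. We use only this qualitative statement. Our aim is the following bound, which does not depend on the support or the energy of the data.

\begin{prop}\label{apriori}
There are $\varepsilon_0>0$ and $r\in(q,q+\mu)$ with the following property. Every solution with $C_0^\infty$ data and $\varepsilon(u)\le\varepsilon_0$ can be written as $u=v+w$, where
\[
\|v\|_{L^r(\R^{1+n})}+\|v\|_{L^\infty_tL^q_x}+\|w\|_{L^q(\R^{1+n})}\lesssim1.
\]
\end{prop}

We first fix an exponent. With $\beta=2-2\sigma$, let
\begin{equation}\label{al}
\alpha_0=\frac{3-k}{2\mu}-\frac{n-5}2=\frac{1+(n-4)\beta}{2(1-\beta)},\qquad
\alpha_1=\frac{13-3k}{8\mu}=\frac{4+5\beta}{8(1-\beta)}\quad(n=4),
\end{equation}
and let $\alpha_1=0$ for $n\ge5$. Condition \eqref{range} says exactly that $\alpha_0,\alpha_1<1$. Fix $\alpha$ with $\max\{7/10,\alpha_0,\alpha_1\}<\alpha<1$.

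Now let $\varphi$ be a radial Schwartz function on $\R^{1+n}$ whose Fourier transform equals $1$ on the unit ball and vanishes outside its double. For dyadic $N$ let $P_{\le N}$ be space-time convolution with $N^{n+1}\varphi(N\cdot)$, and let $P_N=P_{\le N}-P_{\le N/2}$. Put $u_N=P_Nu$, $v=P_{\le1}u$ and $w=u-v$. Define
\[
y_N=\|u_N\|_{Y_{1/N}},\qquad z_N=\sup_{\mathfrak m}\big\||\mathfrak m*u|^{k-1}u_N\big\|_{Y^*_{1/N}},
\]
where $\mathfrak m$ ranges over measures on $\R^{1+n}$ of total variation at most one. With $\omega_N=\min\{N^\alpha,N^{\sigma-1/2}\}$, let
\[
\cY=\|\omega_Ny_N\|_{\ell^2},\qquad\cZ=\|\omega_Nz_N\|_{\ell^2},\qquad\cN(u)=\cZ+\sup_tE(v[t])^{1/2}.
\]

\begin{lem}\label{close}
If $u$ has $C_0^\infty$ data and $\kappa:=\varepsilon(u)+\cN(u)\le2$, then
\[
\cN(u)\lesssim\varepsilon(u)+\kappa^{1+2\nu}.
\]
\end{lem}

\subsection{Proof of Lemma \ref{close}}
\subsubsection{The linear estimate}
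Since $\varphi$ is even, $P_M$ is an average of the operators $\tau_{-h}\delta_h^2$ over $|h|\lesssim1/M$, with rapidly decreasing tails. So \eqref{T} holds with $P_M$ in place of $\delta_h^2$ and $\ell=1/M$.

Let $\Pi_M$ be a smooth radial spatial multiplier which equals $1$ for $M/8\le|\xi|\le2M$ and is supported where $|\xi|\sim M$. The symbol of $P_M(1-\Pi_M)$ is supported away from the light cone. Thus $P_M(1-\Pi_M)=P_M\Pi_M'$, where $\Pi_M'$ is a space-time multiplier at scale $M$ whose symbol is smooth, compactly supported and zero near the cone. We have
\begin{align*}
\Pi_Mu&=\Pi_Mu_L-\Box_+^{-1}(1_{t>0}\Pi_MF(u))-\Box_-^{-1}(1_{t<0}\Pi_MF(u)),\\
\Pi_M'u&=-\Box_+^{-1}\Pi_M'F(u).
\end{align*}
The kernels of $\Pi_M$ and $\Pi_M'$ have mean zero, so these operators are averages of $\delta_h$ at scale $1/M$. Moreover
\[
|\delta_hF(u)|\lesssim(|u|^{k-1}+|\tau_hu|^{k-1})\sum_N|\delta_hu_N|,
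\]
and $\delta_hu_N$ is the convolution of $u_N$ with a measure of mass $O(\min\{1,N|h|\})$. Therefore
\[
y_M\lesssim\|\Pi_Mu[0]\|_{\cH^{1/2}}+\sum_N\min\{N/M,(N/M)^\nu\}\,z_N.
\]
Since $\nu<\sigma-\frac12<\alpha<1$ and $\alpha+\frac12>s_1$, Young's inequality gives $\cY\lesssim\kappa$. By the Littlewood--Paley and Bernstein inequalities,
\begin{equation}\label{w}
\|w\|_{L^q}\lesssim\Big(\sum_{N\ge2}N^{2\sigma-1}\|u_N\|_{L^{q_0}}^2\Big)^{1/2}\lesssim\cY\lesssim\kappa.
\end{equation}

\subsubsection{The commutator}
The function $v$ satisfies the hypotheses of Proposition \ref{mor}, with $G=F(v)-P_{\le1}F(u)$. Let $g_h=\tau_hu-v=\delta_hu+w$. Since $\int\varphi(h)g_h\,dh=0$, we may subtract the linear Taylor term of $F$ at $v$, and so
\[
|G|\lesssim\int|\varphi(h)|(|v|+|\tau_hu|)^{k-2}g_h^2\,dh.
\]
Consequently
\[
|G|(|\partial v|+|v|)\lesssim\int|\varphi(h)|(|v|+|\tau_hu|)^{k-1}(g_h^2+|\partial v|^2)\,dh.
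\]
Both $g_h$ and $\partial v$ have the form $\sum_N\mathfrak m_N*u_N$, where $\mathfrak m_N$ has mass $O((1+|h|)\min\{1,N\})$. For $\mathfrak m$ of mass $O(1)$,
\begin{equation}\label{dN}
\big\||\mathfrak m*u|^{\frac{k-1}2}u_N\big\|_{L^2}^2\lesssim y_Nz_N.
\end{equation}
As $\sum_N\min\{1,N\}/\omega_N<\infty$, we obtain
\begin{equation}\label{G}
\int|G|(|\partial v|+|v|)\,dz\lesssim\cY\cZ,\qquad\text{and hence}\qquad\cE\lesssim\kappa^2.
\end{equation}
Also $\|v\|_{L^\infty}\lesssim\kappa$, by the Bernstein and Sobolev inequalities.

\subsubsection{The nonlinear estimate}
Fix $\mathfrak m$ and put $b=\mathfrak m*v$. By \eqref{w},
\[
\||\mathfrak m*w|^{k-1}u_N\|_{Y^*_{1/N}}\lesssim\kappa^{k-1}y_N.
\]
It remains to estimate $|b|^{k-1}u_N$. By Minkowski's inequality, \eqref{fl} holds for $b$, and $\|b\|_{L^\infty}\lesssim1$. If $N\ge1$, this gives $\||b|^{k-1}\|_{X_{1/N}}\lesssim\kappa^{4\nu}$, and the contribution is $O(\kappa^{4\nu}y_N)$.

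Let $N\le1/2$. Then $u_N=P_Nv$ is $N^{-1}$ times an average of $\partial v$ at scale $1/N$. Applying \eqref{im} with $R=2^i/N$, $i\ge0$, we get
\begin{equation}\label{bil}
\|b\,u_N\|_{L^2}^2\lesssim N^{-2}N^{n+1}N^{-4}\cE^2\lesssim N^{n-5}\kappa^4.
\end{equation}
Let $A=N^{1/\mu}$ and $W=(N|b|^{k+1})^{1/p}$. By \eqref{fl}, $\|W\|_{X_{1/N}}\lesssim\kappa^{4\nu}$. Where $|b|\le A$ we have $|b|^{k-1}\le W$. Where $|b|>A$ we write
\[
|b|^{k-1}=W^{1/2}\,|b|\cdot N^{-\nu}|b|^{k-2-\nu(k+1)}.
\]
The last factor is monotone in $|b|$. It is therefore at most $A^{(k-3)/2}+CN^{-\nu}$. By \eqref{bil} and \eqref{al},
\[
\||b|^{k-1}u_N\|_{Y^*_{1/N}}\lesssim\kappa^{4\nu}y_N+\kappa^2\big(N^{-\alpha_0}+N^{-7/10}\big).
\]
Since $4\nu<\min\{1,k-1\}$ and $\alpha>\max\{\alpha_0,7/10\}$, we conclude that
\begin{equation}\label{Z}
\cZ\lesssim\kappa^{1+4\nu}.
\end{equation}

\subsubsection{The energy}
Let $\Pi$ be a smooth compactly supported spatial multiplier which equals $1$ for $|\xi|\le2$. Then $v=P_{\le1}\Pi u$. Write $\Pi u=\Pi u_L+D$. For all $t$,
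\[
\|\partial\Pi u_L(t)\|_{L^2}+\|\Pi u_L(t)\|_{L^{k+1}}\lesssim\varepsilon(u).
\]
We have $|F(u)|\lesssim|v|^k+|w|^k$ and $1<q/k<2$. So Bernstein's inequality gives
\[
\|\Pi F(u)(t)\|_{L^2}\lesssim\|v\|_{L^\infty}^{\frac{k-1}2}\|v(t)\|_{L^{k+1}}^{\frac{k+1}2}+\|w(t)\|_{L^q}^k\lesssim\kappa^{\frac{k+1}2}+\|w(t)\|_{L^q}^k.
\]
By Duhamel's formula and \eqref{w},
\[
\|\partial D(t)\|_{L^2}+\|D(t)\|_{L^{k+1}}\lesssim(1+|t|)^2\kappa^{\frac{k+1}2}.
\]
Convolving with $\varphi$ yields $E(v[0])\lesssim\varepsilon(u)^2+\kappa^{k+1}$. By \eqref{G} and \eqref{Z},
\[
\sup_tE(v[t])\le E(v[0])+\int|Gv_t|\,dz\lesssim\varepsilon(u)^2+\kappa^{2+4\nu}.
\]
Together with \eqref{Z}, this proves the lemma.\qed

\subsection{Proof of Proposition \ref{apriori}}
\subsubsection{Induction on the scale}
For dyadic $\lambda$, scaling gives
\begin{align*}
\cZ(u^\lambda)^2&=\sum_N\min\{1,N/\lambda\}^{2\alpha-2\sigma+1}N^{2\sigma-1}z_N(u)^2,\\
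\sup_tE\big((P_{\le1}u^\lambda)[t]\big)&=\lambda^{-\beta}\sup_tE\big((P_{\le\lambda}u)[t]\big).
\end{align*}
Since $P_{\le\lambda}=P_{\le\lambda}P_{\le2\lambda}$, it follows that $\cN(u^\lambda)\le C_1\cN(u^{2\lambda})$.

We claim that $\cN(u^\lambda)\to0$ as $\lambda\to\infty$. For the energy term this follows from conservation of energy. For $\cZ$, let $|h|\le1$. By the equation, the energy bound and the compact support, $(\delta_hu)[0]$ is $O(1)$ in $\cH^1$ and $O(|h|)$ in $\cH^0$, with constants depending on $u$. Hence \eqref{pot} gives $\|\delta_hu\|_{L^{q_0}}\le C(u)|h|^{1/2}$. It also gives $u\in L^{q_0}$. Therefore
\[
z_N\lesssim\|u\|_{L^q}^{k-1}\|u_N\|_{L^{q_0}}\le C(u)\min\{1,N^{-1/2}\},
\]
and the claim follows by dominated convergence.

By Lemma \ref{close} there are $\eta_0\in(0,1)$ and $C_2$ such that $\varepsilon(u)\le1$ and $\cN(u)\le\eta_0$ imply $\cN(u)\le C_2\varepsilon(u)$. We may assume $C_1,C_2\ge1$. Let $\varepsilon_0=\eta_0/(C_1C_2)$ and $\varepsilon(u)\le\varepsilon_0$. If $\lambda\ge1$ and $\cN(u^{2\lambda})\le\eta_0$, then
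\[
\cN(u^\lambda)\le C_1C_2\,\varepsilon(u^{2\lambda})\le\eta_0.
\]
Descending from large $\lambda$, we get $\cN(u)\le\eta_0$. So all the estimates in the proof of Lemma \ref{close} hold with $\kappa\le2$. In particular $\|w\|_{L^q}\lesssim1$. Also $\|v\|_{L^\infty_tL^q_x}\lesssim1$, because $v$ is bounded and $q>k+1$.

\subsubsection{The $L^r$ bound}
For dyadic $A\lesssim1$ let $S_A=\{A<|v|\le2A\}$. By Bernstein's inequality, $\|P_{\le M}v\|_{L^\infty}\lesssim M^{n/(k+1)}$. So there is a dyadic $M\sim A^{(k+1)/n}$, $M\le1/2$, such that
\[
|v|\le2\sum_{M<N\le1}|u_N|\quad\text{on}\quad S_A.
\]
We use \eqref{dN} for $N\ge\min\{1,A^\mu\}$ and \eqref{bil} for the other $N$. This gives
\[
\Big(\int_{S_A}|v|^{k+1}dz\Big)^{1/2}\lesssim A^{-\alpha\mu}+A^{\frac{k-3}2}\sum_{M<N<A^\mu}N^{\frac{n-5}2}.
\]
If $n\ge5$, the last term is $O(A^{-\alpha_0\mu}\log(2+1/A))$. If $n=4$, it is
\[
O\big(A^{\frac{k-3}2-\frac{k+1}8}\big)=O(A^{-\alpha_1\mu}).
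\]
Hence $\int_{S_A}|v|^{k+1}dz\lesssim A^{-2\alpha\mu}$. Summing over $A$, we get $\|v\|_{L^r}\lesssim1$ for $r=k+1+(1+\alpha)\mu=q+\alpha\mu$.\qed

\section{Global existence and scattering}\label{sec6}

We now prove Theorem \ref{thm2}. Let $u$ be the maximal solution, defined on $I_{\max}$. After rescaling we may assume $\varepsilon(u)<\varepsilon_0$. Choose data in $C_0^\infty$ which converge to $(f,g)$ in $\cH^\sigma\cap\cH^{1/2}$, and let $u_j$ be the corresponding solutions. For large $j$, Proposition \ref{apriori} gives
\begin{equation}\label{fin}
\int_{\R^{1+n}}\min\{|u_j|^r,|u_j|^q\}\,dz\lesssim1,\qquad\|u_j\|_{L^q(I\times\R^n)}\lesssim1+|I|^{1/q}
\end{equation}
for every interval $I$.

Let $I\subset I_{\max}$ be a compact interval containing $0$. The difference $u_j-u$ solves a linear equation whose potential is bounded in $L^p(I\times\R^n)$, uniformly in $j$. By \eqref{pot}, $u_j\to u$ in $L^{q_0}(I\times\R^n)$. By Fatou's lemma, both bounds in \eqref{fin} hold for $u$ on $I_{\max}$.

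The second bound excludes blow-up in finite time, so $I_{\max}=\R$. The first bound is then \eqref{crit}, and Theorem \ref{thm3} gives $u\in L^q(\R^{1+n})$. By the local theory, $u$ scatters in $\cH^\sigma$. Finally, \eqref{pot} gives $u\in L^{q_0}(\R^{1+n})$. Hence $F(u)\in L^{q_0'}(\R^{1+n})$, and by \eqref{str} the solution scatters in $\cH^{1/2}$ as well.\qed

\end{document}
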